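\documentclass[oneside,11pt]{amsart}
\usepackage[a4paper,width=170mm,top=27mm,bottom=27mm]{geometry}
\usepackage{amsmath,amssymb,esint}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pt}{\partial}
\newcommand{\vare}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cI}{\mathcal I}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\sH}{\mathsf H}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}

\begin{document}
\title[Almost sure global well-posedness for periodic NLS]
{Almost sure global well-posedness for the energy-critical nonlinear Schr\"odinger equation on $\T^d$ below the energy space}
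\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the defocusing energy-critical Schr\"odinger equation on $\T^d$ is almost surely globally well-posed, in every dimension $d\ge3$, for Gaussian data of arbitrary size with regularity slightly below $H^1$. The data have infinite energy and supercritical regularity, and no invariant measure is used. In this range the local solutions of Nahmod--Staffilani, Yue and Luo therefore exist for all time. The main step is a bound for the energy exchanged with the random linear wave which involves no critical Strichartz norm. It combines a Morawetz inequality whose weight solves a Monge--Amp\`ere equation with an estimate for the Gaussian width of the set of all possible nonlinear increments.
\end{abstract}

\keywords{Energy-critical NLS, random initial data, global well-posedness, Morawetz inequality, Gaussian width}
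\maketitle

\section{Introduction}
We consider the long time behavior of the defocusing energy-critical nonlinear Schr\"odinger equation (NLS)
\begin{equation}\label{nls}
 (i\pt_t+\Delta)u=F(u),\qquad F(u)=|u|^au,\qquad a=\frac4{d-2},
\end{equation}
on $\T^d=(\R/2\pi\Z)^d$, $d\ge3$. The nonlinearity is quintic for $d=3$, cubic for $d=4$ and non-algebraic for $d\ge5$. The critical space is $H^1$, which is also the space of the conserved energy
\[
 H(u)=\int_{\T^d}\frac12|\nabla u|^2+\frac1{a+2}|u|^{a+2}\,dx .
\]
Given $\delta>0$ and independent standard complex Gaussians $g_n$, we take the data
\begin{equation}\label{data}
 \phi^\omega(x)=\sum_{n\in\Z^d}b_ng_n(\omega)e^{in\cdot x},\qquad
 \sup_n\,\la n\ra^{d/2+1-\delta}|b_n|<\infty .
\end{equation}
Almost surely $\phi^\omega\in H^s$ for all $s<1-\delta$. In the model case $b_n=\la n\ra^{-d/2-1+\delta}$ one has $\phi^\omega\notin H^{1-\delta}$ almost surely, so the energy is infinite. For small $\delta$, local solutions with these data are known to exist. We show that they are global.

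\subsection{Background and related works}
For data in $H^1(\T^d)$, the local theory of \eqref{nls} is due to Herr, Tataru and Tzvetkov \cite{HTT}, Killip and Visan \cite{KV}, and Kwak and Kwon \cite{KK}. Large data global well-posedness was proved by Ionescu and Pausader \cite{IP} for $d=3$, by Yue \cite{Yue4} for $d=4$, and by Kwak \cite{Kwak} for $d\ge5$. These proofs rest on the Euclidean theorems \cite{CKSTT,RV,Visan}.

Below $H^1$, Nahmod and Staffilani \cite{NS} proved almost sure local well-posedness on $\T^3$ for $\delta<1/12$. They also showed that any prescribed time is reached with positive probability. Yue \cite{Yue} treated the cubic equation. Luo \cite{Luo}, whose paper is our starting point, covered non-algebraic powers and thereby all $d\ge3$. For odd powers, Deng, Nahmod and Yue \cite{DNY2} obtained a local theory for much rougher data.

Nahmod and Staffilani singled out the passage to global solutions as the next problem, and they explained why the two standard methods do not apply. Bourgain's method \cite{B96,DNY1} needs an invariant measure. The high-low method of Colliander and Oh \cite{CO} needs space-time bounds that are polynomial in the energy, and the critical theory cited above does not give such bounds.

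A third method is to estimate the energy of the nonlinear part directly. It was developed for wave equations \cite{BT,Poc}. For the energy-critical NLS on $\R^d$, the conditional result of \cite{BOP} was followed by unconditional ones: for $d=5,6$ in \cite{OOP}, for randomized radial data in \cite{KMV,DLM}, and for other randomizations in \cite{SSW,Marsden}. These arguments exploit Euclidean dispersion, in the form of decay, local smoothing or bilinear smoothing. On the torus the random wave never leaves, and those tools are absent. We know of no earlier almost sure global result for \eqref{nls} with the model data above, in any dimension.

\subsection{Main result}
As in \cite{NS,Luo}, the nonlinear part is smoother than the data only after a change of gauge. Consider
\begin{equation}\label{gauged}
 (i\pt_t+\Delta)y=G(y),\qquad G(y)=F(y)-m(y)y,\qquad
 m(y)=\Big(1+\frac a2\Big)\fint_{\T^d}|y|^a\,dx .
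\end{equation}
Solutions of \eqref{gauged} and \eqref{nls} correspond to each other through
\begin{equation}\label{ungauge}
 u(t)=\exp\Big(-i\int_0^tm(y(t'))\,dt'\Big)y(t).
\end{equation}
The space $Y^1$ is recalled in Section \ref{secY}.

\begin{theorem}\label{main}
Let $d\ge3$. There are $\delta_0,C_0>0$, depending only on $d$, with the following property. Let $0<\delta<\delta_0$ and let $\phi^\omega$ be as in \eqref{data}. Then for almost every $\omega$, the following statements hold for all $\psi\in H^1(\T^d)$.
\begin{itemize}
\item[(i)] Equation \eqref{gauged} with $y(0)=\phi^\omega+\psi$ has a global solution
\[
 y=e^{it\Delta}\phi^\omega+v,\qquad v\in C(\R;H^1)\cap Y^1_{\rm loc}.
\]
It is unique in this class on every interval containing $0$.
\item[(ii)] $\|v(t)\|_{H^1}\le C(\omega,\|\psi\|_{H^1})\la t\ra^{C_0\delta}$ for all $t\in\R$.
\item[(iii)] Let $u^L$ solve \eqref{nls} with data $\psi+\sum_{|n|\le L}b_ng_ne^{in\cdot x}$, $L$ dyadic. As $L\to\infty$, $u^L$ converges to the solution \eqref{ungauge} in $C([-T,T];H^s)$, for all $T<\infty$ and $s<1-\delta$.
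\end{itemize}
\end{theorem}

There is no smallness assumption, and the exceptional set does not depend on $\psi$. The defocusing energy-critical solutions of \cite{NS,Yue,Luo} belong to the class in (i), so they are global when $\delta<\delta_0$. For $d=3$ this solves the problem raised in \cite{NS} for small $\delta$. We have not optimized $\delta_0$, and we do not reach the whole range in which local solutions are known.

\subsection{Some ideas behind the proof}
Let $z_N$ be the part of $e^{it\Delta}\phi^\omega$ at frequency $N$.

\medskip
\noindent\emph{(i) The energy exchange.}
We use the modified energy of \cite{OOP}. As in \cite{BT}, the low frequencies of the random wave are counted with the nonlinear part $v$. The modified energy then changes by the increments of $\la\nabla v,\nabla z_N\ra$, summed over frequencies $N$ which exceed a large power of the energy. Cauchy--Schwarz bounds one increment by about $N^\delta$, and we need $N^{-\gamma}$. We may lose any fixed power of the energy, but we may not use a critical Strichartz norm.

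\medskip
\noindent\emph{(ii) A transport Morawetz inequality.}
We bound the $L^{a+2+2/d}_{t,x}$ norm polynomially in the energy. The Morawetz weight is the potential of the optimal map that carries the mass density to a constant. This is the mechanism of Serre's compensated integrability for gas dynamics \cite{Serre}. His theorem does not apply directly, because the quantum pressure is not a positive tensor. It does have the right sign against this particular weight. The computation is of the kind used by Kolesnikov \cite{Kol} for the Sobolev regularity of optimal maps.

\medskip
\noindent\emph{(iii) The Gaussian width.}
We do not track how $v$ depends on $\omega$. We show instead that $z_N$ is almost orthogonal to the nonlinear increment of \emph{every} approximate solution with moderate energy. By (ii), the gradient of such a function solves a linear equation with a potential from a list of $\exp(N^{d-c})$ candidates and, up to small errors, a source supported on $N^{d-c}$ small cells. We remove the source by imposing $O(N^{d-c})$ linear conditions on $z_N$, which has about $N^d$ degrees of freedom. Gaussian concentration then pays for the union over the list. The source is needed only for $d=3$. Such counting is familiar from sparse recovery \cite{RuV}. Linear evolutions adapted to a potential were used for random data in \cite{Bringmann,DNY1}.

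\medskip
\noindent\emph{(iv) From energy bounds to space-time bounds.}
The usual stability theory is not available on $\T^d$ for large $d$. Following Kwak \cite{Kwak}, we use weak limits of rescaled solutions and their scattering data. These data satisfy a Bessel inequality, which bounds the critical norm on short intervals.

\medskip
Section 2 collects the tools. Section 3 proves the energy bound, and Section 4 the estimates in $Y^1$. Section 5 contains step (iv) and the proof of Theorem \ref{main}.

\section{Notation, definitions and auxiliary tools}
\subsection{Basic notation}
We write $\la f,g\ra=\re\int f\cdot\bar g\,dx$. The letters $L,M,N$ denote dyadic integers. The operators $P_{\le N}$ and $P_N$ are the smooth Littlewood--Paley projections built from a tensor product cutoff, with $P_1=P_{\le1}$. For $S\subset\Z^d$, $P_S$ is the sharp projection. For a free wave $z=e^{it\Delta}f$, $z_N$ is its part with frequencies $N/2<|n|\le N$ (or $|n|\le1$ if $N=1$). On an interval with left endpoint $t_0$ we put
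\[
 \cI f(t)=\int_{t_0}^te^{i(t-t')\Delta}f(t')\,dt'.
\]
For $h=(\tau,x)\in\R^{1+d}$ let $|h|=|\tau|^{1/2}+|x|$ and $D_hf=f(\cdot+h)-f$. For $R\ge1$, $\cS_R$ is convolution with $R^{d+2}\mathsf k(R^2t,Rx)$. Here $\mathsf k$ is a real Schwartz function with integral one and spectrum in the unit ball.

\subsection{Dictionary of constants}
Exponents called $c$ or $C$ are positive and depend only on $d$.
\begin{itemize}
\item $2^*=a+2$, $\ q_0=2^*+\frac2d$, $\ q=\frac{2(d+2)}{d-2}$, $\ p_0=\frac{2(d+2)}d$, and $\sigma(s)=\frac d2-\frac{d+2}s$.
\item $\nu=\frac1{10}$, $\ \beta=\frac12\min\{1,a\}$ and $\sigma=\beta\nu/2$.
\item $p,p_1,r$ are given by $\sigma(p)=\sigma$, $\ \sigma(p_1)=1-\nu$ and $\frac1r=1-\frac2p$. Then
\begin{equation}\label{exps}
 p_0<p<p_1<q,\qquad \nu<\frac2{p_1},\qquad r>2,\qquad \frac1r=\frac\beta{p_1}+\frac{a-\beta}q .
\end{equation}
\item The small numbers $\vare,\gamma$ are fixed in Proposition \ref{width}. After that $\delta_0<\min\{\gamma,1/8\}$ is taken small.
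\end{itemize}
The pair $F'=(\pt_uF,\pt_{\bar u}F)$ has the real first component $(1+\frac a2)|u|^a$, and
\begin{equation}\label{holder}
 |F'(u_1)-F'(u_2)|\lesssim|u_1-u_2|^\beta(|u_1|+|u_2|)^{a-\beta}.
\end{equation}
Since $\frac\beta2+\frac{a-\beta}{2^*}=\frac{2+\beta}d\le1$, it follows that
\begin{equation}\label{holder1}
 \|F'(u_1)-F'(u_2)\|_{L^1_x}\lesssim\|u_1-u_2\|_{L^2_x}^\beta\big(\|u_1\|_{L_x^{2^*}}+\|u_2\|_{L_x^{2^*}}\big)^{a-\beta}.
\end{equation}

\subsection{The $Y^s$-spaces}\label{secY}
Let $V^2$ be the space of functions of bounded $2$-variation. Following \cite{HTT}, set
\[
 \|f\|_{Y^s}^2=\sum_n\la n\ra^{2s}\big\|e^{it|n|^2}\hat f(t,n)\big\|_{V^2}^2,\qquad \|f\|_{Y^s(I)}=\|1_If\|_{Y^s}.
\]
Functions are taken right-continuous and vanishing at $-\infty$. Sharp time cutoffs and bounded Fourier multipliers act boundedly on $Y^s$. On bounded intervals so do Lipschitz functions of time. Also $Y^s\subset L^\infty_tH^s_x$.

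Let $|I|\le2\pi$. The Strichartz estimates of \cite{BD,KV} and the duality of \cite{HTT} give
\begin{gather}
 \|P_Sf\|_{L^s(I\times\T^d)}\lesssim R^{\sigma(s)}\|P_Sf\|_{Y^0}
 \quad\text{if $s>p_0$ and $S$ lies in a cube of side $R\ge1$},\label{str}\\
 \|\cI f\|_{Y^0(I)}\lesssim\sup_g\Big|\int_I\la f,g\ra\,dt\Big|\lesssim\|f\|_{L^1_tL^2_x}.\label{dual}
\end{gather}
The supremum is over $g$ with bounded spatial spectrum and $\|g\|_{Y^0(I)}\le1$. In particular $Y^1(I)\subset L^q_{t,x}$.

The operator $T_\tau f(t)=e^{i\tau\Delta}f(t-\tau)$ is an isometry of $Y^0$. Summing along arithmetic progressions of step $\tau$ gives $\|f-T_\tau f\|_{L^2_{t,x}}\le|\tau|^{1/2}\|f\|_{Y^0}$. By interpolation with Bernstein's inequality, for $S$ as above and $s\ge2$,
\begin{equation}\label{mod}
 \|P_S(f-T_\tau f)\|_{L^s_{t,x}}\lesssim R^{\sigma(s)}(R^2|\tau|)^{1/s}\|P_Sf\|_{Y^0}.
\end{equation}

Let $\mathcal K_N(t)$ be the kernel of $e^{it\Delta}P_{\le N}$. If $k/l$ is a reduced fraction with $l\le N$ and $|\frac t{2\pi}-\frac kl|\le\frac1{lN}$, then $\|\mathcal K_N(t)\|_\infty\lesssim N^dl^{-d/2}(1+N^2|\frac t{2\pi}-\frac kl|)^{-d/2}$; see \cite{B93,KV}. Hence
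\begin{align}
 \|\mathcal K_N(t)\|_\infty&\lesssim N^d(1+N^2|t|)^{-d/2}&&\text{for }|t|\le2\pi/N,\label{disp}\\
 \|\mathcal K_N(t)\|_\infty&\lesssim N^dS^{-d/2}&&\text{for }SN^{-2}\le|t|\le1/S .\label{ext}
\end{align}
For \eqref{ext}, which is the extinction estimate of \cite{IP}, choose $k/l$ by Dirichlet's theorem and note that either $k=0$ or $l\gtrsim S$.

\subsection{Deterministic results}
\begin{theorem}[\cite{HTT,KV,KK,IP,Yue4,Kwak}]\label{torus}
For every $u_0\in H^1(\T^d)$, equation \eqref{nls} has a solution in $C(\R;H^1)\cap Y^1_{\rm loc}$. It conserves mass and energy.
\end{theorem}

Only the local part of this theorem is essential. The $Y^1$ bounds proved below hold on the maximal interval of existence and force it to be $\R$.

\begin{theorem}[\cite{CKSTT,RV,Visan}]\label{euclid}
If $\|U_0\|_{\dot H^1(\R^d)}\le E$, then \eqref{nls} on $\R^d$ has a solution $U\in C(\R;\dot H^1)$ with $U(0)=U_0$ and $\|U\|_{L^q_{t,x}}+\|\nabla U\|_{L^\infty_tL^2_x\cap L^{p_0}_{t,x}}\le C(E)$. Moreover $e^{-it\Delta}U(t)$ converges in $\dot H^1$ as $t\to\pm\infty$.
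\end{theorem}

Apply the Strichartz estimate on $C(E)$ intervals where the $L^q$ norm is small. This gives $\|\nabla F(U)\|_{L^{p_0'}_{t,x}}\le C(E)\|\nabla U(t)\|_2$ for every $t$. Then the Bernstein, Strichartz and Littlewood--Paley inequalities give, with homogeneous projections,
\begin{equation}\label{ThetaU}
 \Theta(U):=\sum_{N\in2^\Z}N^{\nu p_1}\|P_NU\|_{L^{p_1}_{t,x}}^{p_1}\le C(E)\|\nabla U(t)\|_2^2\qquad\text{for every }t\in\R .
\end{equation}

\begin{theorem}[\cite{Li}]\label{MA}
Let $\rho\in C^\infty(\T^d)$ be positive with mean one. There is a unique $\varphi\in C^\infty(\T^d)$ with mean zero such that $\mathrm{Id}+\nabla^2\varphi>0$ and $\det(\mathrm{Id}+\nabla^2\varphi)=\rho$.
\end{theorem}

Periodicity and $\nabla^2\varphi>-\mathrm{Id}$ imply $|\nabla\varphi|\lesssim1$. By the implicit function theorem in H\"older spaces, $\varphi$ depends in a $C^1$ way on a parameter if $\rho$ does.

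\subsection{Probabilistic tools and a counting lemma}
We use two standard facts \cite{Ledoux}. If $X_1,\dots,X_k$ are centered Gaussians with variance at most one, then
\begin{equation}\label{gmax}
 \E\max_i|X_i|^2\lesssim\log(2k).
\end{equation}
If $g$ is a standard Gaussian vector and $\Phi$ is $\Lambda$-Lipschitz, then
\begin{equation}\label{conc}
 \mathbb P\big(\Phi(g)>\E\Phi(g)+s\big)\le\exp(-s^2/2\Lambda^2).
\end{equation}
Call a free wave $z$ \emph{$K$-admissible} if
\begin{equation}\label{adm}
 |\hat z(0,n)|\le K\la n\ra^{-d/2-1+2\delta},\qquad \|z_N\|_{L^\infty_{t,x}}\le KN^{-1+2\delta}
\end{equation}
for all $n$ and $N$. This property is stable under time translation and under deletion of dyadic blocks. The block $z_N$ is $2\pi$-periodic in time, and its supremum is comparable to its maximum on a grid of $O(N^{d+2})$ points. So \eqref{gmax} and the Borel--Cantelli lemma show that $e^{it\Delta}\phi^\omega$ is almost surely $K$-admissible for some $K=K(\omega)$.

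The next lemma is the reason for the gauge. Its proof is a version of the slab count in \cite{Luo}.

\begin{lemma}\label{count}
Let $A,B\in L^1(\R\times\T^d)$, where $A$ has zero spatial mean. Let $\zeta=e^{it\Delta}f$ have spectrum in $|n|\le N$. For $|I|\le2\pi$,
\[
 \big\|\cI(\zeta\,\cS_RA+\bar\zeta\,\cS_RB)\big\|_{Y^0(I)}\lesssim R^{d+2}N^{\frac d2-\frac25}\|\hat f\|_{\ell^\infty}\big(\|A\|_{L^1}+\|B\|_{L^1}\big).
\]
\end{lemma}

\begin{proof}
By Fourier inversion it suffices to treat one mode $e^{i(\tau t+k\cdot x)}$, with $k\ne0$ in the case of $A$. The frequency $n$ of $f$ contributes a multiple of $\int_{t_0}^te^{it'\Omega}dt'$, where
\[
 \Omega=\tau+|n+k|^2-|n|^2\quad\text{for }A,\qquad \Omega=\tau+|k-n|^2+|n|^2\quad\text{for }B .
\]
This integral has size $O(\la\Omega\ra^{-1})$ and total variation $O(1)$. Its $V^2$ norm is therefore $O(\la\Omega\ra^{-1/2})$. Let one coordinate $n_j$ vary, with $k_j\ne0$ in the first case. Then $\Omega$ takes each value in $\tau+\Z$ at most twice. Hence $\sum_{|n|\le N}\la\Omega\ra^{-1}\lesssim N^{d-1}\log(2N)$.
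\end{proof}

\section{Randomized energy estimates}
\subsection{A transport Morawetz inequality}
The free wave $z'$ in the next lemma will be the very high frequency tail of the random wave.

\begin{lemma}\label{mor}
Let $J$ be a compact interval with $|J|\le2\pi$, and let $y\in C(J;H^1)\cap L^q_{t,x}$ solve \eqref{gauged}. Let $E\ge1$ and $0<\ell\le1$. Let $z'$ be a free wave with bounded spectrum such that
\[
 \|y-z'\|_{L^\infty_tH^1}\le E,\qquad \|z'\|_{L_t^\infty B^{1/2}_{\infty,1}}\le\ell^{2d}.
\]
Then $w=e^{\ell^2\Delta}(y-z')$ satisfies on $J$
\begin{gather}
 \|w\|_{L^\infty_tH^1}+\|\pt_tw\|_{L^\infty_tH^{-1}}+\|w\|_{L^{q_0}_{t,x}}\lesssim E^C,\label{mor1}\\
 \|(i\pt_t+\Delta)w-G(w)\|_{L^\infty_tL^1_x}\lesssim E^C\ell^\beta .\label{mor2}
\end{gather}
\end{lemma}

\begin{proof}
Put $\tilde w=y-z'$ and $f=G(y)$, so that $(i\pt_t+\Delta)\tilde w=f$. The first two bounds in \eqref{mor1} follow from Sobolev embedding. H\"older's inequality gives
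\[
 \|F(u_1)-F(u_2)\|_1\lesssim\|u_1-u_2\|_{d/(d-2)}(\|u_1\|_{2^*}+\|u_2\|_{2^*})^a,
\]
and $H^{1/2}\subset L^{d/(d-2)}$. Therefore
\begin{equation}\label{fB}
 \|f\|_{B^{1/2}_{1,\infty}}\lesssim E^C,\qquad\|F(y)-F(w)\|_1\lesssim E^C\ell^{1/2}.
\end{equation}
Also $|m(y)-m(w)|\lesssim E^C\ell^\beta$ by \eqref{holder1}. This proves \eqref{mor2}. It remains to bound the $L^{q_0}$ norm.

\emph{Step 1: conservation laws.} Define
\[
 \rho=e^{\ell^2\Delta}|\tilde w|^2+\rho_0(t),\quad
 \mathbf j=2e^{\ell^2\Delta}\im(\overline{\tilde w}\nabla\tilde w),\quad
 \mathsf S=4e^{\ell^2\Delta}\re(\nabla\overline{\tilde w}\otimes\nabla\tilde w),\quad
 \mathsf p=\tfrac4de^{\ell^2\Delta}|y|^{2^*}.
\]
Here $\rho_0(t)\ge1$ is chosen so that $\fint\rho=1+E^2$. The mass and momentum identities for $\tilde w$ have the sources $2\im(\overline{\tilde w}f)$ and $2\re(\bar f\nabla\tilde w-\overline{\tilde w}\nabla f)$. They hold in distributions because $f\in L^2_{t,x}$. We have $\im(\bar yf)=0$ and $2\re(\bar f\nabla y-\bar y\nabla f)=-\frac4d\nabla|y|^{2^*}$. Thus
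\begin{equation}\label{cons}
 \pt_t\rho=-\dv(\mathbf j+\mathbf k),\qquad
 \pt_t\mathbf j=-\dv(\mathsf S-\nabla^2\rho+\mathsf p\,\mathrm{Id})+\mathbf e,
\end{equation}
where
\[
 \mathbf k=2\nabla\Delta^{-1}e^{\ell^2\Delta}\im(\overline{z'}f),\qquad
 \mathbf e=e^{\ell^2\Delta}\big(2\nabla\re(\bar fz')-4\re(\bar f\nabla z')\big).
\]
In particular $\rho$ and $\mathbf j$ are $C^1$ in time with values in $C^\infty(\T^d)$. We have $\|\mathbf j\|_\infty\lesssim E^2\ell^{-d}$ and $\|\mathbf k\|_\infty\lesssim E^C\ell^d$. Since $\|e^{\ell^2\Delta}X\|_{C^1}\lesssim\ell^{-1}\|X\|_\infty$, duality and \eqref{fB} give $\|\mathbf e\|_1\lesssim E^C$.

Finally $\nabla\rho+i\mathbf j=2e^{\ell^2\Delta}(\overline{\tilde w}\nabla\tilde w)$. The heat kernel is positive, so Cauchy--Schwarz gives the matrix inequality
\begin{equation}\label{CS}
 \rho\,\mathsf S\ge\mathbf j\otimes\mathbf j+\nabla\rho\otimes\nabla\rho .
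\end{equation}

\emph{Step 2: the weight.} Let $\varphi(t)$ be given by Theorem \ref{MA} for the density $\rho(t)/(1+E^2)$, and put $\sH=\mathrm{Id}+\nabla^2\varphi$. The positive matrix $\mathsf C=\rho\sH^{-1}$ is a constant multiple of the cofactor matrix of $\sH$. Hence it is divergence free. Set $\mathcal M(t)=\int\mathbf j\cdot\nabla\varphi$, so that $|\mathcal M|\lesssim E^2$. By \eqref{cons} and $\int(\tr\mathsf S+\mathsf p)\lesssim E^C$,
\[
 \mathcal M'=\int\sH:(\mathsf S-\nabla^2\rho+\mathsf p\,\mathrm{Id})+\int\mathbf j\cdot\nabla\pt_t\varphi+O(E^C).
\]
Write $\|X\|_*^2=\int\mathsf C^{-1}X\cdot X$. By \eqref{CS},
\begin{equation}\label{Mprime}
 \mathcal M'\ge\int\mathsf p\tr\sH-\int\rho\,\sH:\nabla^2\log\rho
 +\Big(\|\mathbf j\|_*^2+\int\mathbf j\cdot\nabla\pt_t\varphi\Big)-O(E^C).
\end{equation}

\emph{Step 3: signs.} Differentiate the logarithm of the Monge--Amp\`ere equation twice in space. Since $\pt_k\pt_l\sH_{ij}=\pt_i\pt_j\sH_{kl}$,
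\[
 \rho\,\pt_k\pt_l\log\rho=\dv(\mathsf C\nabla\sH_{kl})-\rho\,\mathsf G_{kl},\qquad
 \mathsf G_{kl}=\tr(\sH^{-1}\pt_k\sH\,\sH^{-1}\pt_l\sH).
\]
The matrix $\mathsf G$ is the Gram matrix of the symmetric matrices $\sH^{-1/2}(\pt_k\sH)\sH^{-1/2}$. Hence
\[
 -\int\rho\,\sH:\nabla^2\log\rho=\sum_{k,l}\int\mathsf C\nabla\sH_{kl}\cdot\nabla\sH_{kl}+\int\rho\,\sH:\mathsf G\ge0 .
\]
Differentiating the equation in time gives $\dv(\mathsf C\nabla\pt_t\varphi)=-\dv(\mathbf j+\mathbf k)$. Testing with $\pt_t\varphi$, we find $\|\mathsf C\nabla\pt_t\varphi\|_*\le\|\mathbf j+\mathbf k\|_*$. So the bracket in \eqref{Mprime} is at least $-\|\mathbf j\|_*\|\mathbf k\|_*$. This is $O(E^C)$, because $\rho\ge1$ and $\fint\tr\sH=d$ imply $\|X\|_*\lesssim\|X\|_\infty$.

Now integrate \eqref{Mprime} and use $\tr\sH\ge d(\det\sH)^{1/d}$. We obtain $\int_J\int\mathsf p\,\rho^{1/d}\lesssim E^C$. By Jensen's inequality, $\rho\ge|w|^2$ and $\mathsf p\gtrsim(|w|-\|z'\|_\infty)_+^{2^*}$. This completes the proof of \eqref{mor1}.
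\end{proof}

\subsection{Potentials and sparse sources}
Let $\cW_N$ be the set of all $w\in C(J;H^1)$, where $J=[t_0,t_1]$ is any subinterval of $[0,2\pi]$, such that
\begin{equation}\label{class}
\begin{gathered}
 \|w\|_{L^\infty_tH^1}+\|\pt_tw\|_{L^\infty_tH^{-1}}+\|w\|_{L^{q_0}(J\times\T^d)}\le N^\vare,\\
 \|(i\pt_t+\Delta)w-G(w)\|_{L^\infty(J;L^1_x)}\le N^{-2}.
\end{gathered}
\end{equation}
This set is not random. In this subsection and the next, $X\lessapprox Y$ means $X\le C_\vare N^{C\vare}Y$. Exponents $c$ and $C$ do not depend on $\vare$.

We extend each $w$ continuously by constants outside $J$. Interpolation between $H^1$ and $H^{-1}$ gives
\begin{equation}\label{Dw}
 \|D_hw\|_{L^\infty_tL^2_x}\lessapprox|h| .
\end{equation}
Cut $[0,2\pi]\times\T^d$ into \emph{$M$-cells} of duration $2\pi M^{-2}$ and side $2\pi M^{-1}$. These partitions are nested. Fix dyadic numbers $N_-\sim N^{0.98}$ and $N_+\sim N^{1.01}$.

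\begin{lemma}\label{decomp}
Let $\vare$ be small and $N$ large. Then $\cW_N$ splits into at most $\exp(N^{d-1/100})$ classes. To each class belong two functions $V,W$ on $\R\times\T^d$ and a union $Z$ of at most $N^{d-1/100}$ of the $N_+$-cells, with the following properties.
\begin{itemize}
\item[(a)] $V$ is real and has zero spatial mean. Each $U\in\{V,W\}$ has space-time spectrum in $\{|\tau|\le N^2,|n|\le N\}$, and
\begin{gather*}
 \|U\|_\infty\le N^{4/3},\qquad\|U\|_{L^\infty_tL^2_x}\le N^{1/3},\qquad
 \|U\|_{L^\infty_tL^1_x}+\sup_h|h|^{-\beta}\|D_hU\|_{L^\infty_tL^1_x}\lessapprox1,\\
 N_-\|\nabla U\|_{L^\infty_tL^2_x}+\|\Delta U\|_{L^\infty_tL^2_x}+\|\pt_tU\|_{L^\infty_tL^2_x}\lessapprox N_-^2 .
\end{gather*}
\item[(b)] For $w$ in the class and $1\le k\le d$, put $\mathcal R=(i\pt_t+\Delta)\pt_kw-V\pt_kw-W\overline{\pt_kw}$. Then for all smooth $\xi$,
\[
 \Big|\int_J\la\mathcal R,\xi\ra\,dt\Big|\lessapprox N^{-c}\big(\|\xi\|_\infty+N^{-1}\|\nabla\xi\|_\infty\big)+\|\nabla\xi\|_{L^\infty(Z)} .
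\]
\end{itemize}
\end{lemma}

\begin{proof}
Let $\lambda=N^{0.32}$ if $d=3$, and $\lambda^a=N^{\beta/200}$ if $d\ge4$. Write $F=F_1+F_2$, where $F_1$ is $F$ times a smooth function of $|u|/\lambda$ which equals $1$ for $|u|\le\lambda$ and $0$ for $|u|\ge2\lambda$. Then $\pt_uF_1$ is real, and $F_1'$ satisfies \eqref{holder} and \eqref{holder1}. Moreover
\begin{equation}\label{lip}
 |F_1'(u_1)-F_1'(u_2)|\lesssim
 \begin{cases}\min\{\lambda,|u_1|+|u_2|\}^3\,|u_1-u_2|,&d=3,\\ \lambda^a|u_1-u_2|^\beta,&d\ge4.\end{cases}
\end{equation}
Together with \eqref{Dw} this gives
\begin{equation}\label{DF}
 \|D_hF_1'(w)\|_{L^\infty_tL^2_x}\lessapprox N^{-c}(1+N_-|h|).
\end{equation}

\emph{Step 1: there are few potentials.} Let $w^{M}$ be obtained by averaging $w$ on each $M$-cell, and put $w^{1/2}=0$. By \eqref{Dw}, $\|w-w^M\|_{L^2_{t,x}}\lessapprox M^{-1}$. For $M\le N_-$, round the real and imaginary parts of $w^M-w^{M/2}$ towards zero to multiples of $N^{-0.01}$. By Chebyshev's inequality, the result is nonzero on $\lessapprox M^dN^{0.02}$ of the $M$-cells.

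Let $\hat w$ be the sum of these rounded functions. Its possible values on a cell are polynomially many in $N$. So the logarithm of the number of possible functions $\hat w$ is $\lessapprox N_-^dN^{0.02}\lesssim N^{d-0.04}$. Also $\|w^{N_-}-\hat w\|_\infty\lessapprox N^{-0.01}$. Apply \eqref{lip} to the pairs $(w,w^{N_-})$ and $(w^{N_-},\hat w)$, and use $\|w^{N_-}\|_{L^6_{t,x}}\lessapprox1$ if $d=3$. We get
\begin{equation}\label{net}
 \|F_1'(w)-F_1'(\hat w)\|_{L^2([0,2\pi]\times\T^d)}\lessapprox N^{-c}.
\end{equation}

\emph{Step 2: the large values for $d\ge4$.} Here we take $Z=\varnothing$. Since $q_0/2\ge a+1/d$,
\begin{equation}\label{F2high}
 \|\nabla F_2(w)\|_{L^1(J\times\T^d)}\lesssim\big\||w|^a1_{|w|>\lambda}\big\|_{L^2(J\times\T^d)}\|\nabla w\|_{L^\infty_tL^2_x}\lessapprox\lambda^{-1/d}.
\end{equation}

\emph{Step 3: the large values for $d=3$.} Now $q_0=20/3$. We first bound $P_Mw$ in $L^5(J\times\T^3)$ for $2\le M\le N^2$. For spatial translations,
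\[
 \|D_hF(w)\|_{L^1_{t,x}}\lesssim\|D_hw\|_{L^{5/2}_{t,x}}\|w\|^4_{L^{20/3}_{t,x}}\lessapprox|h|^{7/10}.
\]
Hence $\|(i\pt_t+\Delta)P_Mw\|_{L^1_{t,x}}\lessapprox M^{-7/10}$. The bound \eqref{disp} at frequency $2M$ has time integral $O(M)$. So on an interval of length at most $1/M$, Young's inequality and the $TT^*$ argument give
\[
 \|e^{it\Delta}P_Mf\|_{L^1_tL^\infty_x}\le M^{-1/2}\|e^{it\Delta}P_Mf\|_{L^2_tL^\infty_x}\lesssim\|P_Mf\|_2,\qquad
 \|\cI P_Mg\|_{L^1_tL^\infty_x}\lesssim M\|P_Mg\|_{L^1_{t,x}}.
\]
Summing over $O(M)$ intervals yields $\|P_Mw\|_{L^1_tL^\infty_x}\lessapprox M^{3/10}$. Split $|P_Mw|$ at the height $M^{9/20}$:
\begin{equation}\label{L5}
 \|P_Mw\|_{L^5}^5\le M^{-3/4}\|P_Mw\|_{L^{20/3}}^{20/3}+M^{9/10}\|P_Mw\|_{L^1_tL^\infty_x}\|P_Mw\|^2_{L^\infty_tL^2_x}\lessapprox M^{-3/4}.
\end{equation}
For $M>N^2$, interpolation between $L^2$ and $L^{20/3}$ gives $\|P_Mw\|_{L^5}^5\lessapprox M^{-5/7}$.

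Next apply the embedding $H^1_tH^2_x\subset L^\infty$ and Poincar\'e's inequality on each rescaled $M$-cell $Q$. By \eqref{class},
\begin{equation}\label{sample}
 \sum_Q\Big(\sup_Q|P_Mw|^2+\big(\operatorname*{osc}_QP_{\le M}w\big)^2\Big)\lessapprox M^5M^{-2}=M^3 .
\end{equation}
Let $Z$ consist of the $N_+$-cells that contain a point of $J\times\T^3$ at which
\[
 |P_{\le N_+}w|>\lambda/2,\qquad\text{or}\qquad|P_Mw|^2>M^3N^{-2.98}\ \text{ for some }N_+<M\le N^{1.36}.
\]
By \eqref{sample} there are $\lessapprox N^{2.98}$ cells of the second kind. Among the cells of the first kind, the oscillation exceeds $\lambda/4$ on $\lessapprox N_+^3\lambda^{-2}$ of them. On the others $|P_{\le N_+}w|>\lambda/4$ everywhere. Of these, $\lessapprox N_+^5\lambda^{-20/3}$ lie in $J\times\T^3$, and $\lessapprox N_+^3\lambda^{-2}$ meet $\pt J\times\T^3$. In total $Z$ has $\lessapprox N^{2.98}$ cells.

Let $Z^c=(J\times\T^3)\setminus Z$. On $Z^c$ we have $|F_2(w)|\lesssim|P_{>N_+}w|^5$. For $N_+<M\le N^{1.36}$,
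\[
 \|P_Mw\|^5_{L^5(Z^c)}\lessapprox(M^3N^{-2.98})^{3/2}M^{-2}\le N^{-1.07}.
\]
For larger $M$ we use \eqref{L5} and the line after it. Summing the $L^5$ norms,
\begin{equation}\label{F2three}
 \|F_2(w)\|_{L^1(Z^c)}\lessapprox N^{-1.02},\qquad\text{while}\qquad\|F_2(w)\|_{L^1(J\times\T^3)}\lessapprox1 .
\end{equation}

\emph{Step 4: the classes.} Put two functions in the same class if they have the same $\hat w$ and the same $Z$. For small $\vare$ the number of classes is as claimed. Pick one $w_*$ in each class and set
\[
 V=\cS_{N_-}\Big(\pt_uF_1(w_*)-\fint\pt_uF_1(w_*)\Big),\qquad W=\cS_{N_-}\pt_{\bar u}F_1(w_*).
\]
We have $|F_1'(u)|\lesssim\lambda^a$, and $|F_1'(u)|\lesssim\lambda|u|^3$ if $d=3$. These bounds, \eqref{holder1} and \eqref{DF} give (a).

For any $w$ in the class, $|m(w)-\fint\pt_uF_1(w)|\lesssim\lambda^{-2}\|w\|_{2^*}^{2^*}$. So \eqref{DF} and \eqref{net} give
\[
 \|\pt_uF_1(w)-m(w)-V\|_{L^2(J\times\T^d)}+\|\pt_{\bar u}F_1(w)-W\|_{L^2(J\times\T^d)}\lessapprox N^{-c}.
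\]
Thus $\mathcal R$ is the sum of three terms: a term of size $\lessapprox N^{-c}$ in $L^1_{t,x}$, the term $\pt_kF_2(w)$, and the derivative of the error in \eqref{class}. Now (b) follows from \eqref{F2high} or \eqref{F2three}.
\end{proof}

\subsection{The Gaussian width of the nonlinear increments}
\begin{proposition}\label{width}
There are $\vare,\gamma>0$, depending only on $d$, such that the following holds for $\delta<\gamma$ and $z=e^{it\Delta}\phi^\omega$. Almost surely, for all sufficiently large $N$,
\begin{equation}\label{widthest}
 \sup_{w\in\cW_N}\big|\la\nabla w(t_1),\nabla z_N(t_1)\ra-\la\nabla w(t_0),\nabla z_N(t_0)\ra\big|\le N^{-\gamma}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $k$. Up to a constant factor, $\pt_kz_N=N^\delta\zeta$, where
\[
 \zeta=N^{-d/2}\sum_{N/2<|n|\le N}\tilde b_ng_ne^{in\cdot x-it|n|^2},\qquad|\tilde b_n|\le1 .
\]
Fix a class from Lemma \ref{decomp}, with its $V,W,Z$. Regard $g=(g_n)_{N/2<|n|\le N}$ as a vector in a real Euclidean space. Let $\Phi(g)$ be the supremum over the class of $\big|\la\pt_kw,\zeta\ra|_{t_0}^{t_1}\big|$. This is a seminorm, and
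\begin{equation}\label{PhiLip}
 \Phi(g)\lessapprox N^{-d/2}|g| .
\end{equation}
We first prove $\E\Phi(g)\lessapprox N^{-c}$. All norms below are taken on $[0,2\pi]\times\T^d$.

\emph{Step 1: an adapted wave.} Let $\Pi$ be the sharp projection to $|n|\le4N$, and solve
\[
 \pt_t\eta=i\Delta\eta-i\Pi(V\eta),\qquad\eta(0)=\zeta(0).
\]
Since $V$ is real, the propagator $\mathcal U(t)$ is unitary on $\Pi L^2$. Hence
\[
 \sum_{|n|\le4N}|(\mathcal U(t)e^{in\cdot})(x)|^2=\#\{|n|\le4N\},
\]
and each $\eta(t,x)$ is a Gaussian with variance $O(1)$. Differentiating the equation, estimating in $L^2_x$ and using Bernstein's inequality, we get
\begin{equation}\label{etader}
 \|\pt_t^j\pt_x^\alpha\eta\|_\infty\lesssim_{j,\alpha}N^{d+2j+|\alpha|}\|\eta\|_\infty .
\end{equation}
So $\|\eta\|_\infty$ is at most twice the maximum of $|\eta|$ on a fixed grid of $N^C$ points. By \eqref{gmax},
\begin{equation}\label{etasup}
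 \E\big(\|\eta\|_\infty^2+\|\zeta\|_\infty^2+\max_n|g_n|^2\big)\lessapprox1 .
\end{equation}

\emph{Step 2: $\eta$ is close to $\zeta$.} By unitarity,
\[
 \|\eta(t)-\zeta(t)\|_2^2=-2\int_0^t\la\eta,iV\zeta\ra\,dt'.
\]
Let $R^{d+2}=N^{1/30}$ and $V^\flat=\cS_R(1_{[0,2\pi]}V)$. By Lemma \ref{decomp}(a), $\|V-V^\flat\|_{L^1_{t,x}}\lessapprox R^{-\beta}$. The function $\zeta_1=\cI(iV^\flat\zeta)$ satisfies $\Pi\zeta_1=\zeta_1$, so
\[
 \frac d{dt}\la\eta,\zeta_1\ra=\la\eta,iV^\flat\zeta\ra+\la\eta,iV\zeta_1\ra .
\]
Lemma \ref{count} gives $\|\zeta_1\|_{L^\infty_tL^2_x}\lessapprox N^{1/30-2/5}\max|g_n|$. Since $\|V\|_{L^\infty_tL^2_x}\le N^{1/3}$, we obtain
\[
 \|\eta-\zeta\|^2_{L^\infty_tL^2_x}\lessapprox\|\eta\|_\infty\big(R^{-\beta}\|\zeta\|_\infty+N^{-1/30}\max|g_n|\big).
\]
By \eqref{etasup},
\begin{equation}\label{close}
 \E\|\eta-\zeta\|_{L^\infty_tL^2_x}\lessapprox N^{-c}.
\end{equation}

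\emph{Step 3: a test function.} Let $\chi$ be a smooth radial real multiplier at scale $N$. We take it equal to $1$ for $N/2\le|n|\le N$ and supported in $N/4\le|n|\le2N$. Set
\[
 \theta=-\tfrac12\Delta^{-1}\chi\eta,\qquad\xi=\chi\eta+W\bar\theta,\qquad
 \mathcal L\xi=(\pt_t-i\Delta+iV)\xi-iW\bar\xi .
\]
For $w$ in the class we have on $J$
\begin{equation}\label{pair}
 \frac d{dt}\la\pt_kw,\xi\ra=\la\pt_kw,\mathcal L\xi\ra+\la\mathcal R,i\xi\ra .
\end{equation}
The correction $W\bar\theta$ cancels the term $-iW\overline{\chi\eta}$ in $\mathcal L\xi$. What remains is
\[
 \mathcal L\xi=i[V,\chi]\eta+(\pt_tW-i\Delta W)\bar\theta-2i\nabla W\cdot\nabla\bar\theta
 +W\,\overline{\tfrac i2\Delta^{-1}\chi(V\eta)}+iVW\bar\theta-i|W|^2\theta .
\]
The operator $\Delta^{-1}\chi$ has norm $O(N^{-2})$ on $L^\infty$. The kernel of $\chi$ shows that $\|[V,\chi]\eta\|_2\lesssim N^{-1}\|\nabla V\|_2\|\eta\|_\infty$. Therefore Lemma \ref{decomp}(a) gives
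\begin{equation}\label{xi}
\begin{gathered}
 \|\mathcal L\xi\|_{L^\infty_tL^2_x}\lessapprox\big(N_-/N+N^{-1/3}\big)\|\eta\|_\infty,\qquad
 \|\xi\|_\infty+N^{-1}\|\nabla\xi\|_\infty\lesssim\|\eta\|_\infty,\\
 \|\xi-\zeta\|_{L^\infty_tL^2_x}\lesssim\|\eta-\zeta\|_{L^\infty_tL^2_x}+N^{-2/3}\|\eta\|_\infty .
\end{gathered}
\end{equation}
The derivatives of $\xi$ also obey the bound \eqref{etader}.

\emph{Step 4: removal of the source.} The map $g\mapsto\xi$ is real-linear. Let $\mathcal H$ be the subspace of those $g$ for which $\xi$ vanishes to order $100(d+3)$ at the center of every cell of $Z$. Its codimension is $O(N^{d-1/100})$. For $g\in\mathcal H$, Taylor's formula and $N/N_+\sim N^{-1/100}$ give $\|\nabla\xi\|_{L^\infty(Z)}\lesssim N^{-1}\|\eta\|_\infty$. So \eqref{pair}, \eqref{xi} and Lemma \ref{decomp}(b) show that
\[
 \Phi(g)\lessapprox\Psi(g):=N^{-c}\|\eta\|_\infty+\|\eta-\zeta\|_{L^\infty_tL^2_x}\qquad\text{for }g\in\mathcal H .
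\]
The function $\Psi$ is a seminorm on the whole space. Split the Gaussian vector as $g=g'+g''$ with $g'\in\mathcal H$ and $g''\perp\mathcal H$. The two parts are independent and centered, so $\E\Psi(g')\le\E\Psi(g)$ by Jensen's inequality. By \eqref{PhiLip}, \eqref{etasup} and \eqref{close},
\[
 \E\Phi(g)\lessapprox\E\Psi(g)+N^{-d/2}\,\E|g''|\lessapprox N^{-c}+N^{-1/200}.
\]

\emph{Step 5: the union over the classes.} By \eqref{conc} and \eqref{PhiLip}, for large $N$,
\[
 \mathbb P\big(\Phi>\E\Phi+N^{-1/300}\big)\le\exp(-N^{d-1/150-C\vare}).
\]
There are at most $\exp(N^{d-1/100})$ classes. Fix $\vare$ small. Then, outside an event of probability $e^{-N}$, we have $\Phi\le N^{-2\gamma}$ for all classes and all $k$, with some $\gamma=\gamma(d)\in(0,1)$. Since $\delta<\gamma$, the Borel--Cantelli lemma finishes the proof.
\end{proof}

\subsection{Conclusion}
From now on we fix $\omega$ and $K$ with three properties: $\phi^\omega\in H^s$ for all $s<1-\delta$, the wave $z=e^{it\Delta}\phi^\omega$ is $K$-admissible, and \eqref{widthest} holds for $N\ge K$. This is possible for almost every $\omega$. Put $z^L=\sum_{N\le L}z_N$. Let $y^L$ be the solution of \eqref{gauged} with data $\psi+z^L(0)$ which comes from Theorem \ref{torus}.

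\begin{proposition}\label{energy}
If $\delta_0$ is small, then for all $L$ and $t$,
\[
 \|y^L(t)-z^L(t)\|_{H^1}\le C(K,\|\psi\|_{H^1})\la t\ra^{2\delta/\gamma}.
\]
\end{proposition}

\begin{proof}
Implicit constants may depend on $K$, $\delta$ and $\|\psi\|_{H^1}$. Fix $T$ and a large dyadic $N_0$. Write
\[
 z_{\rm hi}=\sum_{N_0<N\le L}z_N,\qquad v=y^L-z_{\rm hi},\qquad
 \mathcal E(t)=\frac12\|\nabla v\|_2^2+\frac1{2^*}\|y^L\|_{2^*}^{2^*}.
\]
By \eqref{adm}, $\mathcal E(0)\lesssim N_0^{4\delta}$. Both $H(y^L)$ and $\|\nabla z_{\rm hi}\|_2$ are constant in time, so
\begin{equation}\label{incr}
 \mathcal E(t)-\mathcal E(0)=-\sum_{N_0<N\le L}\la\nabla v,\nabla z_N\ra\Big|_0^t .
\end{equation}
Suppose that $\mathcal E\le\mathcal E(0)+1$ between $0$ and $t$, where $|t|\le T$. By conservation of mass, $\|v\|_{H^1}\lesssim N_0^{2\delta}$ there.

Fix $N\in(N_0,L]$. Put $C_1=25d/\beta$, $\ell=N^{-3/\beta}$ and $z'=\sum_{N^{C_1}<M\le L}z_M$. By \eqref{adm},
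\[
 \|y^L-z'\|_{H^1}\lesssim N^{2C_1\delta},\qquad\|z'\|_{B^{1/2}_{\infty,1}}\lesssim N^{-C_1/4}\ll\ell^{2d}.
\]
Cut the interval between $0$ and $t$ at the multiples of $2\pi$. On each piece, Lemma \ref{mor} shows that $w=e^{\ell^2\Delta}(y^L-z')$ belongs to $\cW_N$, after a time translation by a multiple of $2\pi$. Here we need $\delta_0$ small in terms of $\vare$ and $d$, and $N_0$ large. The translation does not change $z_N$.

The difference $y^L-z'-v$ is a free wave, so its pairing with $\Delta z_N$ is constant. Removing $e^{\ell^2\Delta}$ changes $\la\nabla w,\nabla z_N\ra$ by $O(N^{-1})$. So \eqref{widthest} and \eqref{incr} give
\[
 |\mathcal E(t)-\mathcal E(0)|\lesssim\la T\ra N_0^{-\gamma}.
\]
The left side is at most $1/2$ if $N_0$ is a large multiple of $\la T\ra^{1/\gamma}$. By continuity, $\mathcal E\le\mathcal E(0)+1$ on $[-T,T]$. Hence $\|y^L-z^L\|_{H^1}\lesssim N_0^{2\delta}$ there.
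\end{proof}

\section{Nonlinear estimates}
In this section $|I|\le1$. We measure coefficients in the norm
\[
 \|A\|_\cB=\|A\|_{L^r(\R\times\T^d)}+\sup_h|h|^{-2\sigma}\|D_hA\|_{L^r(\R\times\T^d)} .
\]

\subsection{A bilinear estimate}
The next lemma is a variant of the bilinear estimate of Kwak and Kwon \cite{KK}. We prove it by the orthogonality argument of \cite{HTT}.

\begin{lemma}\label{bil}
Let $f,g\in Y^0$ be supported in $I\times\T^d$, and let $f^*\in\{f,\bar f\}$. For dyadic $R,N,M$,
\begin{equation}\label{bil1}
 \Big|\iint P_RA\,(P_Nf)^*\,\overline{P_Mg}\Big|\lesssim\mathsf w\,\|A\|_\cB\|P_Nf\|_{Y^0}\|P_Mg\|_{Y^0}
\end{equation}
with $\mathsf w=(NM/R^2)^\sigma$. If $R\ll N\sim M$, one may take $\mathsf w=(R/N)^c+R^{-c}$. Consequently
\begin{equation}\label{bil2}
 \|\cI(Af^*)\|_{Y^0(I)}\lesssim\|A\|_\cB\|f\|_{Y^0}.
\end{equation}
\end{lemma}

\begin{proof}
The first bound follows from H\"older's inequality, \eqref{str} and $\|P_RA\|_{L^r}\lesssim R^{-2\sigma}\|A\|_\cB$.

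Let $R\ll N\sim M$. By spatial orthogonality we may assume that each of $P_Nf$ and $P_Mg$ has spectrum in one cube of side $R$. Put $\mu=R^2(N/R)^{1/2}$. Restrict $P_RA$ smoothly to time frequencies at most $\mu$. The error is $O(\mu^{-\sigma}\|A\|_\cB)$ in $L^r$. Replace $f$ by $\int\mu\,\mathsf k_0(\mu\tau)T_\tau f\,d\tau$, and likewise $g$. Here $\mathsf k_0$ is a Schwartz function with integral one and spectrum in $[-1,1]$. The bound \eqref{str} holds for these averages on all of $\R$, by Minkowski's inequality. By \eqref{mod}, all the errors are acceptable with $\mathsf w=(R/N)^c$.

If $f^*=\bar f$, the remaining integral vanishes, because $\mu\ll N^2$. If $f^*=f$, it only couples frequencies with $||n|^2-|n'|^2|\lesssim\mu$. So we may also localize both functions to shells $\{j\mu\le|n|^2<(j+1)\mu\}$. Some coordinate has size $\gtrsim N$ on the whole cube. Hence a shell meets the cube in
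\[
 \lesssim R^{d-1}(1+\mu/N)=R^d\big(R^{-1}+(R/N)^{1/2}\big)
\]
lattice points. Interpolating the resulting Bernstein bound with \eqref{str} for some $s\in(p_0,p)$ gives the gain.

Finally, the integral in \eqref{bil1} vanishes unless the two largest of $R,N,M$ are comparable. So \eqref{bil2} follows from \eqref{dual} and Schur's test.
\end{proof}

\subsection{Estimates for the coefficients}
Let $[u]_I=\|1_Iu\|_{L^{p_1}}+\sup_h|h|^{-\nu}\|D_h(1_Iu)\|_{L^{p_1}}$. By \eqref{holder} and \eqref{exps},
\begin{equation}\label{coef}
 \|1_IF'(u)\|_\cB\lesssim[u]_I^\beta\,\|u\|_{L^q(I\times\T^d)}^{a-\beta}.
\end{equation}

\begin{lemma}\label{bracket}
Let $z$ be $K$-admissible and let $\Gamma(t)$ be real and Lipschitz. Then
\[
 [e^{i\Gamma}(z+v)]_I\lesssim(1+\|\Gamma'\|_\infty)(K+\|v\|_{Y^1(I)}).
\]
\end{lemma}

\begin{proof}
The factor $e^{i\Gamma}$ is handled by the product rule for differences. By \eqref{adm} and Bernstein's inequality, $\|z\|_\infty\lesssim K$ and $\|D_hz\|_\infty\lesssim K|h|^{1/2}$. The cutoff $1_I$ adds $O(K|h|^{2/p_1})$ in $L^{p_1}$.

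Translation by $h=(\tau,x)$ is the composition of $T_{-\tau}$ with the multiplier $e^{in\cdot x-i\tau|n|^2}$. So \eqref{str} and \eqref{mod} give
\[
 \|D_hP_N(1_Iv)\|_{L^{p_1}}\lesssim N^{-\nu}\min\{1,N|h|\}^{2/p_1}\|v\|_{Y^1(I)} .
\]
Now sum in $N$, using $\nu<2/p_1$.
\end{proof}

\subsection{Conclusion}
We say that $y=z+v$ is a \emph{$(K,E)$-solution} on $I$ if it solves \eqref{gauged}, $z$ is a $K$-admissible free wave with bounded spectrum, $v\in C(I;H^1)\cap Y^1(I)$, and $\|v\|_{L^\infty_tH^1}\le E$. We then write
\[
 A=1_I(\pt_uF(y)-m(y)),\qquad B=1_I\pt_{\bar u}F(y).
\]
Thus $\nabla G(y)=A\nabla y+B\nabla\bar y$ on $I$, and $A$ has zero spatial mean.

\begin{lemma}\label{apriori}
Let $\delta_0$ be small. If $y$ is a $(K,E)$-solution with $\|y\|_{L^q(I\times\T^d)}\le\Lambda$, then
\[
 \|v\|_{Y^1(I)}+\|A\|_\cB+\|B\|_\cB+|I|^{-1/4}\|\cI(A\nabla z+B\nabla\bar z)\|_{Y^0(I)}\le C(K,E,\Lambda).
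\]
\end{lemma}

\begin{proof}
Put $\mathsf a=\|1_IF'(y)\|_\cB$, so that $\|A\|_\cB+\|B\|_\cB\lesssim\mathsf a$. By \eqref{dual} and $\|\nabla z_N\|_\infty\lesssim KN^{2\delta}$, the block $z_N$ contributes $O(\mathsf aKN^{2\delta}|I|^{1/2})$ to $\cI(A\nabla z+B\nabla\bar z)$.

For a second bound let $R^{d+2}=N^{1/5}$. Use Lemma \ref{count} for $\cS_RA$ and $\cS_RB$, and \eqref{dual} for the remainders. This gives $O(\mathsf aKN^{2\delta}(N^{-1/5}+R^{-2\sigma}))$. The geometric mean of the two bounds is summable in $N$ if $\delta_0$ is small. Hence
\[
 \|\cI(A\nabla z+B\nabla\bar z)\|_{Y^0(I)}\lesssim\mathsf aK|I|^{1/4}.
\]
Apply \eqref{bil2} to $A\nabla v+B\nabla\bar v$ and to $G(y)=(|y|^a-m(y))y$. With \eqref{coef} and Lemma \ref{bracket} we get
\[
 \|v\|_{Y^1(I)}\lesssim E+\|y\|_{L^q(I\times\T^d)}^{a-\beta}\big(K+\|v\|_{Y^1(I)}\big)^{1+\beta}.
\]
The same holds on every subinterval. Each Fourier coefficient of $v$ is Lipschitz in time. So by dominated convergence $\|v\|_{Y^1([t_0,t))}$ is continuous in $t>t_0$, and its limit at $t_0$ is $O(E)$. Split $I$ into $C(K,E,\Lambda)$ intervals with small $L^q$ norm and use a continuity argument on each.
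\end{proof}

\begin{lemma}\label{diff}
For $j=1,2$, let $u_j=e^{i\Gamma_j}(z^{(j)}+v_j)\in C(I;L^2)$ solve \eqref{nls}. Assume that $z^{(j)}$ is $K$-admissible and $\|\Gamma_j'\|_\infty+\|v_j\|_{Y^1(I)}\le\Lambda$. Then for any $t_0\in I$,
\[
 \|u_1-u_2\|_{L^\infty(I;L^2)}\le C(K,\Lambda)\|u_1(t_0)-u_2(t_0)\|_2 .
\]
\end{lemma}

\begin{proof}
We have $\|u_j\|_{L^q_{t,x}}\lesssim K+\Lambda$. So $F(u_j)\in L^2_{t,x}$ and $u_j\in Y^0(I)$. The difference solves a linear equation with the coefficients $\int_0^1F'(u_2+s(u_1-u_2))\,ds$. By \eqref{coef} and Lemma \ref{bracket}, we can split $I$ into $C(K,\Lambda)$ intervals on which these are small in $\cB$. Apply \eqref{bil2} on each of them.
\end{proof}

\section{Proof of Theorem \ref{main}}
\subsection{From energy bounds to space-time bounds}
\begin{proposition}\label{crit}
For all $K,E$ there are $\Lambda(E)<\infty$ and $\tau(K,E)>0$ such that every $(K,E)$-solution on an interval $I$ with $|I|\le\tau$ satisfies $\|y\|_{L^q(I\times\T^d)}\le\Lambda$.
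\end{proposition}

\begin{proof}
Let $y_n=z^{(n)}+v_n$ be $(K,E)$-solutions on $I_n=[0,\tau_n]$, with $\tau_n\to0$ and $\|y_n\|_{L^q(I_n\times\T^d)}=\Lambda$. It suffices to show that $\Lambda\le C(E)$. By Lemma \ref{apriori}, $v_n$ is bounded in $Y^1(I_n)$. We pass to subsequences freely.

\emph{Step 1: an additive quantity.} For $s>p_0$ put
\[
 \mathsf v_n(N,t,x)=N^{-\frac{d-2}2}|P_Nv_n(t,x)|,\qquad
 \Theta_{n,s}=\sum_NN^{d+2}\int_{I_n}\int_{\T^d}\mathsf v_n^s\,dx\,dt .
\]
By \eqref{str}, $\Theta_{n,s}$ is bounded in $n$. By Bernstein's inequality, $\mathsf v_n\lesssim E$. Let $\mathsf m_n=\sup_NN^\nu|P_Nv_n|$. As in Hedberg's proof of the Sobolev inequality,
\[
 |v_n|\lesssim\sum_N\min\big\{EN^{\frac{d-2}2},N^{-\nu}\mathsf m_n\big\}\le C(E)\,\mathsf m_n^{p_1/q}.
\]
So $\|v_n\|_{L^q}^q\le C(E)\Theta_{n,p_1}$. Since $\|z^{(n)}\|_{L^q(I_n\times\T^d)}\to0$, it is enough to prove
\begin{equation}\label{goal}
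 \limsup_n\Theta_{n,p_1}\le C(E).
\end{equation}
Each $N$ contributes at most $C(E)N^2\tau_n$ to $\Theta_{n,p_1}$. So the frequencies with $N^2\tau_n\le1$ contribute $C(E)$. The region $\mathsf v_n\le\kappa$ contributes at most $\kappa^{p_1-p}\Theta_{n,p}\le1$, for a small $\kappa$ independent of $n$.

There remains the set $\mathcal X_n$ of points $(N,t,x)$ with $N^2\tau_n>1$ and $\mathsf v_n>\kappa$. By the equation, $\pt_tv_n$ is bounded in $H^{-1}$. So $\mathsf v_n$ is uniformly Lipschitz in the variables $(N^2t,Nx)$. Hence the unit box in these variables around a point of $\mathcal X_n$ contributes a fixed positive amount to $\Theta_{n,p}$. It follows that a bounded number of boxes covers $\mathcal X_n$.

Call a sequence $(N_n,t_n,x_n)\in\mathcal X_n$ a \emph{frame}; necessarily $N_n\to\infty$. Call two frames \emph{orthogonal} if their separation
\[
 |\log(N_n/N_n')|+N_n^2|t_n-t_n'|+N_n\operatorname{dist}(x_n,x_n')
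\]
tends to infinity. Along a subsequence, there are finitely many pairwise orthogonal frames such that every point of $\mathcal X_n$ has bounded separation from one of them.

\emph{Step 2: Euclidean limits.} Fix one of the frames and set
\[
 U_n(t,x)=N_n^{-\frac{d-2}2}v_n(t_n+N_n^{-2}t,x_n+N_n^{-1}x),\qquad x\in\R^d .
\]
The rescaled time intervals converge to an interval $J\ni0$ of length at least one. Extend $U_n$ by constants in time. By the Arzel\`a--Ascoli theorem, $U_n$ converges in $C_{\rm loc}(\R;L^2_{\rm loc})$. The limit has $L^\infty_t\dot H^1$ norm at most $E$ and lies in $L^q(J\times\R^d)$. The rescaled free wave and the rescaled gauge term tend to zero, and $a+1<2^*$. So the limit solves \eqref{nls} on $J\times\R^d$.

On $J$ the limit agrees with the solution $U$ of Theorem \ref{euclid} that has the same value at $t=0$. Indeed, both nonlinearities lie in $L^2_{t,x}$. So the difference lies in $L^{p_0}_{t,x}$ locally in time. It solves a linear equation with coefficients in $L^{(d+2)/2}_{t,x}$, and hence it vanishes by the Strichartz estimate.

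Let $t_-=\inf J$ and $\Psi=\lim_{t\to t_-}e^{-it\Delta}\nabla U(t)\in L^2(\R^d)$. For each $M\in2^\Z$, $P_MU_n$ converges to $P_MU$ pointwise and boundedly on $J\times\R^d$. So the part of $\mathcal X_n$ near our frame contributes at most $\Theta(U)+o(1)$ to $\Theta_{n,p_1}$. By \eqref{ThetaU}, $\Theta(U)\le C(E)\|\Psi\|_2^2$. Label the frames by $j$. Then \eqref{goal} follows once we prove
\begin{equation}\label{bessel}
 \sum_j\|\Psi^j\|_2^2\le E^2 .
\end{equation}

\emph{Step 3: $\Psi$ is seen by the initial data.} Let $\vartheta$ be a vector field with $\hat\vartheta\in C_c^\infty(\R^d\setminus\{0\})$. Let $\zeta_n$ be the free wave whose value at $t_n$ is the periodization of $N_n^{d/2}\vartheta(N_n(x-x_n))$. Then $\|\zeta_n\|_2\to\|\vartheta\|_2$. We claim that
\begin{equation}\label{claim}
 \la\nabla v_n(0),\zeta_n(0)\ra\to\la\Psi,\vartheta\ra .
\end{equation}
At the time $t_n+N_n^{-2}t$ the pairing $\la\nabla v_n,\zeta_n\ra$ equals $\la\nabla U_n(t),e^{it\Delta}\vartheta\ra_{\R^d}$. By Step 2 this proves \eqref{claim} if $t_->-\infty$.

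If $t_-=-\infty$, put $I_n'=[0,t_n-SN_n^{-2}]$. It suffices to show that
\begin{equation}\label{weak}
 \lim_{S\to\infty}\limsup_{n\to\infty}\Big|\int_{I_n'}\la\nabla G(y_n),i\zeta_n\ra\,dt\Big|=0 .
\end{equation}
By Lemma \ref{apriori}, the terms with $\nabla z^{(n)}$ are $O(\tau_n^{1/4})$, and the coefficients $A,B$ are bounded in $\cB$. In the terms with $\nabla v_n$, decompose the coefficient into the pieces $P_RA$ or $P_RB$. Fix a large $D$.
\begin{itemize}
\item The ranges $R\ge DN_n$ and $D\le R\le N_n/D$ contribute $O(D^{-c})$, by \eqref{bil1}.
\item The range $R<D$ contributes $O_D(\tau_n^{1/2})$, by putting the coefficient in $L^1_tL^\infty_x$.
\item The range $N_n/D<R<DN_n$ contributes $O_D(N_n^{-\sigma}\|\zeta_n\|_{L^p(I_n'\times\T^d)})$, by H\"older's inequality and \eqref{str}.
\end{itemize}
Once $\tau_n\le1/S$, \eqref{ext} gives $|\zeta_n|\lesssim N_n^{d/2}S^{-d/2}$ on $I_n'$. By interpolation with \eqref{str}, the last contribution is $O_D(S^{-c})$. Let $n$, $S$ and $D$ tend to infinity in this order. This proves \eqref{weak}, and hence \eqref{claim}.

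\emph{Step 4: orthogonality.} Choose a field $\vartheta^j$ for each frame. For $j\ne k$ we have $\la\zeta_n^j(0),\zeta_n^k(0)\ra\to0$. If the scales separate, the spectra are eventually disjoint. If the scales are comparable and the times separate, we use \eqref{ext}. Otherwise the positions separate, and we use the decay of Schwartz functions. So \eqref{claim} gives
\[
 \sum_j\la\Psi^j,\vartheta^j\ra=\lim_n\Big\la\nabla v_n(0),\sum_j\zeta_n^j(0)\Big\ra\le E\Big(\sum_j\|\vartheta^j\|_2^2\Big)^{1/2}.
\]
By density, \eqref{bessel} follows.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\omega$, $K$, $z^L$ and $y^L$ be as in Proposition \ref{energy}, and put $v^L=y^L-z^L$. Fix $T$. By that proposition, $y^L$ is a $(K,E)$-solution on $[-T,T]$, with $E$ independent of $L$. Cut $[-T,T]$ into intervals of length at most $\min\{1,\tau(K,E)\}$. Proposition \ref{crit} and Lemma \ref{apriori} give
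\[
 \sup_L\|v^L\|_{Y^1([-T,T])}<\infty .
\]
The numbers $m(y^L(t))$ are also uniformly bounded. So Lemma \ref{diff} shows that $u^L$ is a Cauchy sequence in $C([-T,T];L^2)$. Let $u$ be its limit.

The sequence $u^L$ is bounded in $L^\infty_tL^{2^*}_x$. Hence $F(u^L)\to F(u)$ in $C_tL^1_x$, and $m(u^L)\to m(u)$ uniformly. Thus $u$ solves \eqref{nls}, and $y^L$ converges in $C_tL^2_x$ to the solution $y$ of \eqref{gauged} related to $u$ by \eqref{ungauge}. By Fatou's lemma, $v=y-e^{it\Delta}\phi^\omega$ belongs to $Y^1([-T,T])$. Its Fourier coefficients are continuous, so $v\in C([-T,T];H^1)$ by dominated convergence. Since $T$ is arbitrary, $y$ is global.

If two solutions in the class of (i) have the same data, Lemma \ref{diff} shows that the associated solutions of \eqref{nls} coincide. The gauge depends only on $|u|$, so the two solutions coincide too. This proves (i).

Statement (ii) follows from Proposition \ref{energy}, with $C_0=2/\gamma$. Finally, $u^L$ is bounded in $C([-T,T];H^s)$ for every $s<1-\delta$. Interpolation with the convergence in $L^2$ gives (iii).
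\end{proof}

\end{document}
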